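# Tight inapproximability of domination, covering and hitting for axis-parallel rectangles

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that minimum dominating set in intersection graphs of axis-parallel rectangles has no $o(\log N)$-approximation unless NP has quasi-polynomial-time algorithms. The same holds for covering points by axis-parallel rectangles. Thus the greedy algorithm is optimal for both problems, up to a constant factor. We also prove an $\Omega(\log\log N)$ lower bound, under randomized quasi-polynomial reductions, for hitting rectangles by given points. This matches the algorithm of Aronov, Ezra and Sharir. For all three problems, only APX-hardness was known.

## 1. Introduction

All rectangles are axis-parallel and lie in the plane. We consider three unweighted problems, with $N$ the total number of input objects.

- **Domination.** Given rectangles, find a minimum dominating set of their intersection graph.
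- **Cover.** Given points and rectangles, choose the fewest rectangles covering all the points.
- **Hitting.** Given points and rectangles, choose the fewest of the points hitting all the rectangles.

### Previous results

The greedy algorithm gives ratio $O(\log N)$ for all three problems. Bounded VC-dimension gives $O(\log \mathrm{OPT})$ [BG]. For Hitting, Aronov, Ezra and Sharir [AES] obtained $O(\log\log \mathrm{OPT})$.

Bandyapadhyay, Maheshwari, Mehrabi and Suri [BMMS] pointed out that no sub-logarithmic approximation is known for Domination. They gave a $(2+\varepsilon)$-approximation for rectangles anchored at a diagonal.

The best lower bound was APX-hardness, due to Erlebach and van Leeuwen [EL] for Domination and to Chan and Grant [CG] for Cover and Hitting. See [BCM, Table 1] for the status of geometric covering in 2026. Pach and Tardos [PT] proved tight lower bounds on $\varepsilon$-nets, but these limit only the natural linear program.

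Logarithmic hardness is known for abstract set systems of bounded VC-dimension [KAR]. Recently, Elbassioni, Gajjala and Ray [EGR] used the Unique Games theorem to prove NP-hardness of every constant ratio for hitting boxes in $\mathbb R^3$ and halfspaces in $\mathbb R^6$.

### New results

**Theorem 1.** There is $c>0$ such that neither Domination nor Cover has a polynomial-time $(c\log N)$-approximation for large $N$, unless $\mathrm{NP}\subseteq \mathrm{DTIME}(n^{O((\log\log n)^2)})$.

**Theorem 2.** There is $\gamma>0$ such that approximating Domination or Cover within $(\log N)^\gamma$ is NP-hard.

**Theorem 3.** There is $c>0$ such that Hitting has no polynomial-time $(c\log\log N)$-approximation for large $N$, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\operatorname{polylog} n})$. It has no constant-factor approximation unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

Theorems 1 and 3 are tight up to the constant $c$. Section 8 extends Theorems 1 and 2 to cubes in $\mathbb R^3$ and halfspaces in $\mathbb R^4$. None of the proofs uses Unique Games.

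### Outline

We view points as paths in a butterfly network and rectangles as its arcs (Section 2). This quickly gives Theorem 2 (Section 3).

Theorem 1 needs a gap of order $K$ in an instance of size $2^{O(K)}$. We hash the labels of a tuple of variables to one of about $K$ *cells*. Given a cheap set of arcs, we build a path that avoids it and still serves most cells. The unserved cells pass to the next block of the network. There one variable of the tuple changes, and each cell has a bounded number of children.

Section 4 shows that this branching process decays geometrically for unsatisfiable inputs, so successive blocks can be geometrically shorter. Section 5 shows how a short block can serve an adaptively chosen small set of cells. Section 6 combines the two. Section 7 proves Theorem 3 by a separate argument.

### Conventions and cited tools

Logarithms are binary. All $L^p$ norms use the uniform probability measure.

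A *label cover* instance is a bipartite graph with an alphabet $\Sigma$ and a map $\pi_e:\Sigma\to\Sigma$ on each edge. A labeling $\sigma$ satisfies $e=(u,v)$ if $\pi_e(\sigma(u))=\sigma(v)$. The *value* is the largest fraction of edges that a labeling satisfies. In both reductions below, satisfiable 3SAT formulas of size $n$ give value 1.

**(LC1)** [R, F] For every $\ell$, there is an $n^{O(\ell)}$-time reduction to $15^\ell$-regular label cover with $|\Sigma|\le 7^\ell$, in which unsatisfiable formulas give value $2^{-\Omega(\ell)}$. (Apply parallel repetition to the clause–variable game of 3SAT-5, with three copies of each clause and five of each variable.)

**(LC2)** [MR] For $\eta=\eta(n)\ge 1/\log n$, there is a reduction to label cover with $\log|\Sigma|\le \eta^{-O(1)}$, in which unsatisfiable formulas give value at most $\eta$. It runs in time polynomial in $n$ and $|\Sigma|$.

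We also use a standard mixing estimate. For a finite field $\mathbb F$ and $x,y\in\mathbb F^2$, put $[x,y]=x_1y_1+x_2+y_2$. For nonempty $A\subseteq\mathbb F$, let
$$K_A(y,x)=\frac{|\mathbb F|}{|A|}\,\mathbf 1\big([x,y]\in A\big).$$
Every row and column of $K_A$ has mean 1, and
$$\big|\mathbb E_{x,y}\, f(y)(K_A(y,x)-1)g(x)\big|\le |\mathbb F|^{-1/2}\|f\|_2\|g\|_2. \tag{1}$$
Indeed, if $|A|=1$, distinct $y,y'$ have one common neighbour when $y_1\ne y_1'$ and none otherwise. So the adjacency matrix has degree $|\mathbb F|$ and second singular value $|\mathbb F|^{1/2}$. Averaging gives the general case.

## 2. Networks and rectangles

The correspondence between butterflies and rectangles appears in Pătraşcu [P]. Keeping only some of the arcs as rectangles follows Pach and Tardos [PT].

A *network* has blocks $j=0,\dots,J$. Block $j$ has $L_j$ layers, an alphabet $Q_j$, and a *key set* $Z_j$, which we identify with a cyclic group. The set of *states* is
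$$\Omega=\prod_j \big(Z_j\times Q_j^{L_j}\big).$$
A state $x$ has digits $x_{j,0}\in Z_j$ and $x_{j,\ell}\in Q_j$ for $1\le\ell\le L_j$.

A *path* is a pair $(x,y)\in\Omega^2$. Its *key* in block $j$ is $x_{j,0}+y_{j,0}$. The path starts at state $y$ and reaches $x$ by overwriting digits, block by block. In block $j$ it overwrites digits $(j,1),\dots,(j,L_j)$ and then digit $(j,0)$. For a fixed key, this last step is a bijection of $\Omega$.

An *arc* of layer $(j,\ell)$ is a triple (key, state, new digit) in $Z_j\times\Omega\times Q_j$. A path *uses* the arc if it has that key, is in that state just before overwriting $(j,\ell)$, and writes that digit.

Order the values of $x$ lexicographically, with digit order
$$(0,0),(0,1),\dots,(0,L_0),(1,0),(1,1),\dots$$
Order the values of $y$ lexicographically, with digit order
$$(J,0),(J,L_J),\dots,(J,1),(J-1,0),(J-1,L_{J-1}),\dots$$
Using a given arc prescribes exactly a prefix of $x$ and a prefix of $y$. Hence **paths are the points of an $|\Omega|\times|\Omega|$ grid, and the paths using an arc form a rectangle.**

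We will call some arcs *real* and the others *blank*, and call some paths *targets*. Let $\tau$ be the minimum number of real arcs meeting every target. The case $\tau=\infty$ is easy to detect and can arise only from unsatisfiable formulas, so we ignore it.

**Lemma 4.** Given the real arcs and the targets, one can construct in time $|\Omega|^{O(1)}$ a Cover instance of optimum $\tau$ and a Domination instance of optimum between $\tau$ and $\tau+|\Omega|$.

*Proof.* For Cover, take the targets and the rectangles of the real arcs.

For Domination, enlarge these rectangles by $1/3$ on every side. Replace each target by a square of side $1/10$ centred on it. For each column $x$, add the strip $[x+0.2,x+0.3]\times[0,|\Omega|+1]$.

The strips dominate all enlarged rectangles, so a cover together with the strips is dominating. Conversely, a square meets only the enlarged rectangles that contain it. So a dominating set yields a cover: discard its strips and replace each of its squares by a rectangle containing that square. ∎

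## 3. Proof of Theorem 2

Apply (LC2) with $\eta=1/(9g^2)$, where the integer $g$ is a sufficiently small power of $\log n$. Let $E$ be the edge set and $m=\lceil\log|\Sigma|\rceil$. Choose a prime $k$ with $2gm<k\le4gm$. By the choice of $g$, we have $k^2=O(\log n)$.

As in [NW], assign to each label $a$ the graph $\Gamma(a)\subseteq\mathbb F_k^2$ of a distinct polynomial of degree less than $m$. Any $2g$ of these sets have a union of size at least $2gk-2g^2m>gk$.

**The network.** Use two blocks, each with key set $E$, alphabet $\{0,1\}$, and layers indexed by $\mathbb F_k^2$. Then $|\Omega|=n^{O(1)}$. A key represents its left endpoint in block 0 and its right endpoint in block 1. An arc is real if it leaves its digit unchanged. Each layer has $W=|E||\Omega|$ real arcs.

A path *catches* label $a$ in a block if it uses a real arc of that block in a layer of $\Gamma(a)$. A path is a target if its keys represent the ends of an edge $e$ and, for every $a$, it catches $a$ in block 0 or $\pi_e(a)$ in block 1.

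**Completeness.** Let $\sigma$ satisfy all edges. For each key representing a vertex $v$, take all real arcs with that key in the layers $\Gamma(\sigma(v))$. This gives $\tau\le2kW$.

**Soundness.** Suppose a set $D$ of at most $gkW/4$ real arcs meets every target. For each key and layer, pair up the states that differ only in that layer's digit. If either real arc leaving a pair is in $D$, route both states along their blank arcs. Otherwise route both along their real arcs. For each key, this routing avoids $D$ and is a bijection in every layer.

Choose a uniform state $\omega$, to be used between the two blocks. For each vertex $v$, choose a uniform incident edge as its key. If $v$ is a left vertex, follow the routing backwards from $\omega$ through block 0. If it is a right vertex, follow it forwards through block 1. Let $S_v$ be the set of labels that this half-path does not catch.

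For every edge $e=(u,v)$, the two half-paths form a path avoiding $D$. This path is not a target, so $\pi_e(S_u)\cap S_v\neq\emptyset$.

For a uniform edge, each of the two keys is uniform, so the expected number of blank arcs on the path is at most $2|D|/W\le gk/2$. With probability at least $1/2$ there are at most $gk$ blank arcs, and then $|S_u|,|S_v|<2g$. Choosing a random label from each $S_v$ therefore gives value at least $1/(8g^2)>\eta$.

Thus unsatisfiable formulas give $\tau>gkW/4$. Since $|\Omega|\le W$, Lemma 4 gives a gap of $\Omega(g)$ for both problems. ∎

## 4. A contracting branching operator

Fix the conjugate exponents $p=21/20$ and $p'=21$. We first put soundness in analytic form. The operator viewpoint is inspired by [DS], and the expander step is that of [M].

**Lemma 5.** For every $\varepsilon>0$ there are an alphabet $\Sigma$ and a polynomial-time reduction from 3SAT with the following properties. The output is a directed multigraph $(V,E)$, with all in- and out-degrees equal, and relations $\Phi_e\subseteq\Sigma^2$.

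- If the formula is satisfiable, some labeling of $V$ satisfies every relation.
- Otherwise, for all $F,F':V\times\Sigma\to\mathbb R_{\ge0}$,
$$\mathbb E_{e=(v,v')}\sum_{(a,a')\in\Phi_e}F(v,a)F'(v',a')\le\varepsilon\,\Big\|\sum_aF(\cdot,a)\Big\|_p\Big\|\sum_aF'(\cdot,a)\Big\|_{p'}. \tag{2}$$

*Proof.* Take (LC1) with small constant soundness $\eta$. Identify its two sides with one set $V$, and let a label be a pair consisting of a left and a right label. In the unsatisfiable case, at most an $\eta$ fraction of the edges can be satisfied, even if tails and heads use different labelings.

Take an explicit constant-degree expander on $V$ whose normalized second singular value is at most $\lambda$. A new label of $v$ lists old labels for all its expander neighbours. A new edge consists of an expander step, an old edge, and another expander step. It checks the old relation on the listed labels.

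Completeness is preserved. So is the soundness bound $\eta$: let each vertex take the label listed for it by a random neighbour, independently for tails and heads. The new walk operator $A$ satisfies $\|A-\mathbb E\|_{2\to2}\le\lambda$. By Riesz–Thorin interpolation with the $L^1$ bound 2, both $A-\mathbb E$ and its adjoint have $L^p$ norm at most $2\lambda^{2/p'}$.

Put $u=\sum_aF(\cdot,a)$ and $u'=\sum_aF'(\cdot,a)$, normalized so that $\|u\|_p=\|u'\|_{p'}=1$. Draw two independent labelings with probabilities proportional to $F$ and $F'$. The left side of (2) equals $\mathbb E[u(v)u'(v')\mathbf 1(e\text{ satisfied})]$. For any $H>1$:

- edges with $u(v),u'(v')\le H$ contribute at most $H^2\eta$;
- edges with $u(v)>H$ contribute at most $H^{1-p}+2\lambda^{2/p'}$;
- edges with $u'(v')>H$ contribute at most $H^{1-p'}+2\lambda^{2/p'}$.

Choose $H$ large, and then $\eta$ and $\lambda$ small. ∎

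Let $G$ be a finite vector space over $\mathbb F_2$, and let $t\ge1$. A *question* is a tuple
$$q=((v_1,h_1),\dots,(v_t,h_t)),\qquad v_i\in V,\quad h_i:\Sigma\to G.$$
Let $\mathcal Q$ be the set of questions. The *hash* of a labeling $\sigma$ at $q$ is $\sum_i h_i(\sigma(v_i))$.

A random *move* $q\to q'$ chooses a uniform index $i$, a uniform edge $e=(v_i,v_i')$ leaving $v_i$, and a fresh uniform $h_i'$. It replaces $(v_i,h_i)$ by $(v_i',h_i')$. Moves preserve the uniform distribution on $\mathcal Q$. With $q$ uniform, define
$$(Tf)(q',c)=\mathbb E\Big[\sum_{(a,a')\in\Phi_e}f\big(q,\;c+h_i(a)+h_i'(a')\big)\;\Big|\;q'\Big].$$
By Jensen's inequality, $\|T\|_{p\to p}\le|\Sigma|^2$.

Given $\delta>0$, call $q$ *typical* if
$$\big|\mathbb E_i\,\chi(h_i(a)+h_i(a'))\big|\le\delta$$
for all $a\ne a'$ and all nontrivial characters $\chi$ of $G$. By Hoeffding's inequality,
$$\Pr[q\text{ is atypical}]\le2|G||\Sigma|^2e^{-\delta^2t/2}. \tag{3}$$
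Call $\alpha:\mathcal Q\times G\to[0,1]$ *sparse* if it vanishes for atypical $q$ and $\mathbb E_c\,\alpha(q,c)\le\delta$ for every $q$.

**Lemma 6 (contraction).** Suppose (2) holds and $\delta$ is small enough in terms of $\varepsilon$ and $|\Sigma|$. For all sparse $\alpha,\beta$ and all $f\ge0$,
$$\big\|\alpha^{1/p}\,T(\beta^{1/p'}f)\big\|_p\le2\varepsilon\|f\|_p.$$

*Proof.* Here $o(1)$ refers to $\delta\to0$, uniformly in $V$, $G$ and $t$. Call $f\ge0$ *thin* if it vanishes for atypical $q$ and each $f(q,\cdot)$ is supported on at most a $\sqrt\delta$ fraction of $G$. Write $q_{-i}$ for $q$ without its $i$-th entry, and define
$$(Uf)(i,q_{-i},v_i,b)=\mathbb E_{h_i}\sum_a f(q,b+h_i(a)).$$

**Claim.** If $f$ is thin and $s\in\{p,p'\}$, then $\|Uf\|_s\le(1+o(1))\|f\|_s$.

Normalize $\|f\|_s=1$, and let $s'$ be conjugate to $s$. Let $B$ be the set of tuples $(i,q_{-i},v_i,b)$ at which the sum defining $Uf$ is nonzero with probability more than $\delta^{1/4}$ over $h_i$. By Hölder's inequality, the part of $Uf$ outside $B$ has norm at most $|\Sigma|\delta^{1/(4s')}=o(1)$. By Markov's inequality, for each $(i,q_{-i},v_i)$ the set $B$ contains at most a $|\Sigma|\delta^{1/4}$ fraction of the values $b$.

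By duality, it remains to bound
$$\mathbb E_{i,q,b}\sum_a f(q,b+h_i(a))\,\psi(i,q_{-i},v_i,b),$$
where $\psi\ge0$ is supported on $B$ and $\|\psi\|_{s'}=1$.

For fixed $(i,q)$, view each term $(b,a)$ as an edge from $b$ to $c=b+h_i(a)$ in a $|\Sigma|$-regular bipartite multigraph. Each $b$ selects an incident edge maximizing $f(q,c)$. Each $c$ selects an incident edge maximizing the value of $\psi$ at $b$.

*Edges selected by both ends* form a matching. By Hölder's inequality they contribute at most 1.

*Edges not selected by $b$.* Put $u=f(q,\cdot)^{s/2}$. The expected sum of $f^s$ over these edges is at most
$$\sum_{a\ne a'}\mathbb E\,u(b+h_i(a))\,u(b+h_i(a')).$$
Fix a typical $q$ and average over $i$ and $b$. Fourier expansion bounds each term by $(\mathbb Eu)^2+\delta\,\mathbb Eu^2\le(\sqrt\delta+\delta)\,\mathbb Eu^2$. So the sum is $o(1)$. The expected sum of $\psi^{s'}$ over all edges is $|\Sigma|$, so by Hölder's inequality these edges contribute $o(1)$.

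*Edges not selected by $c$.* Put $u=\psi^{s'/2}$, viewed as a function of $b$. The expected sum of $\psi^{s'}$ over these edges is at most
$$\sum_{a\ne a'}\mathbb E\,u(c+h_i(a))\,u(c+h_i(a')).$$
The function $u$ does not depend on $h_i$, and its two arguments are independent and uniform. So each term equals $\mathbb E(\mathbb E_bu)^2\le|\Sigma|\delta^{1/4}$. These edges also contribute $o(1)$, which proves the claim.

Now let $f$ and $g$ be thin. Substituting $c=b+h_i'(a')$ gives
$$\langle g,Tf\rangle=\mathbb E\sum_{(a,a')\in\Phi_e}f(q,b+h_i(a))\,g(q',b+h_i'(a')).$$
Fix $(i,q_{-i},b)$, average over the independent $h_i$ and $h_i'$, and apply (2). Hölder's inequality and the claim give
$$\langle g,Tf\rangle\le\varepsilon\|Uf\|_p\|Ug\|_{p'}\le(\varepsilon+o(1))\|f\|_p\|g\|_{p'}.$$
Finally, $\alpha^{1/p}\le\mathbf 1(\alpha>\sqrt\delta)+o(1)$, and this indicator is thin. The same holds for $\beta^{1/p'}$. Since $T$ is positive and has norm at most $|\Sigma|^2$, the lemma follows by duality. ∎

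## 5. A routing lemma

Consider one block with a fixed key. It has $L$ layers and alphabet $Q=\mathbb F^2$, where $|\mathbb F|=2^r$. Let $M\le2^{r/16}$ be a power of two. Partition $\mathbb F$ into a half $A_0$ and $M$ equal parts $A_1,\dots,A_M$.

An arc of layer $\ell$ that changes digit $y$ to $x$ is blank if $[x,y]\in A_0$. If $[x,y]\in A_i$ with $i\ge1$, the arc is real and *serves the cell* $(\ell,i)$. There are $LM$ cells.

Let $D$ be a set of real arcs. A cell $c$ is *marked* at a state if more than a $1/r$ fraction of the arcs that leave this state and serve $c$ lie in $D$.

Write $s_0,\dots,s_L$ for the states visited in the block. The *blank walk* takes a uniform blank arc in each layer. It preserves the uniform distribution on states. We write $\mathbb E^0$ for expectation under this walk. For $c=(\ell,i)$, let $m_c$ indicate that $c$ is marked at $s_{\ell-1}$.

For a set $R$ of cells, let $\operatorname{col}(R)$ count the cells of $R$ that share their layer with another cell of $R$.

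**Lemma 7 (routing).** Let $r$ exceed a suitable absolute constant. Let $(R,s_0)$ have any joint distribution in which $s_0$ is uniform and $R$ is a set of at most $L$ cells. There is a randomized routing that avoids $D$ and makes $s_L$ uniform, such that the set $P\subseteq R$ of unserved cells satisfies
$$\Pr[c\in P\mid s_L=s]\le\mathbb E^0[\mathbf 1(c\in R)\,m_c\mid s_L=s]+\operatorname{err}(s,c). \tag{4}$$
Here $0\le\operatorname{err}\le1$ and
$$\mathbb E_s\sum_c\operatorname{err}(s,c)\le\mathbb E\operatorname{col}(R)+\frac{L(8\log M+40)}r. \tag{5}$$

*Proof.* We define the routing one layer at a time. Let $P_\ell$ be the set of cells of $R$ still unserved after layer $\ell$. In layer $\ell$, write $s_{\ell-1}=(z,y)$ and $s_\ell=(z,x)$, where $z$ consists of the unchanged digits. Condition on $(P_{\ell-1},z)$, and let $\nu$ be the conditional density of $y$ relative to the uniform distribution.

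Unless $P_{\ell-1}$ has exactly one cell $c=(\ell,i)$ in this layer, take a step of the blank walk. If it has exactly one, call $y$ *good* when $\nu(y)\le\Lambda:=2^{r/8}$ and $c$ is unmarked at $(z,y)$.

**Step 1: serving $c$ without changing the law of $x$.** Put
$$\nu_g=\nu\,\mathbf 1_{\rm good},\qquad w=\mathbb E\nu_g,\qquad K_0=K_{A_0},\qquad K_i=K_{A_i}.$$
The blank step gives $(y,x)$ the density $\nu(y)K_0(y,x)$. We modify this density on good rows only, preserving both marginals, so that
$$\Pr[y\text{ is good and }c\text{ is not served}]\le3/r. \tag{6}$$

If $w\le1/r$, no change is needed. Otherwise we exchange the heads of pairs of blank arcs. Define
$$\Gamma(y,x,y',x')=\nu_g(y)\nu_g(y')\,K_0(y,x)K_0(y',x')\,K_i(y,x')K_i(y',x).$$

Multiply $\Gamma$ by any function, bounded in absolute value by 1, of one of the four pairs that appear in the kernels. In the expectation of this product, we can replace the other three kernels by 1, one at a time. For each replacement, fix the two variables not in that kernel and apply (1). The total error is at most
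$$\zeta:=48\Lambda^2M^2\,2^{-r/2}\le48\cdot2^{-r/8}.$$
Writing $\mu(y,x)=\mathbb E_{y',x'}\Gamma$, we obtain
$$\|\mu-w\nu_gK_0\|_1\le\zeta,\qquad \mathbb E\big[\Gamma\,\mathbf 1((y,x')\in D)\big]\le w^2/r+\zeta.$$
The second bound uses that $c$ is unmarked for good $y$.

Let $\theta=\min(1,w\nu_gK_0/\mu)$, with $\theta=1$ where $\mu=0$. Set
$$\Gamma'=\frac1w\,\Gamma\,\theta(y,x)\,\theta(y',x')\,\mathbf 1\big((y,x')\notin D,\ (y',x)\notin D\big).$$
This is symmetric under $(y,x)\leftrightarrow(y',x')$, and its $(y,x)$-marginal is at most $\nu_gK_0$. We have $\mathbb E\Gamma\ge w^2-\zeta$. The factors $\theta$ remove at most $2\zeta$ of this mass, and the indicator removes at most $2w^2/r+2\zeta$. For large $r$, therefore,
$$\mathbb E\Gamma'\ge w-2/r-5r\zeta\ge w-3/r.$$

Now route according to the density
$$\nu(y)K_0(y,x)-\mathbb E_{y',x'}\Gamma'(y,x,y',x')+\mathbb E_{y',x'}\Gamma'(y,x',y',x).$$
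It is nonnegative and has the same $y$-marginal as before. By symmetry of $\Gamma'$, it also has the same $x$-marginal. The added mass lies on arcs outside $D$ that serve $c$. This proves (6).

**Step 2: proof of (4).** By Step 1, the pair $(P_{\ell-1},s_\ell)$ has exactly the law that a blank step would give it. In particular, every $s_\ell$ is uniform.

Fix a cell $c$ and follow the measure $s\mapsto\Pr[c\in P_\ell,\ s_\ell=s]$. In every layer other than that of $c$, it evolves by the blank step. In the layer of $c$, the event $c\in P_\ell$ splits into two parts:

- The cell $c$ is in $P_{\ell-1}$ and is marked. Then the unmodified blank step is used.
- The cell $c$ is in $P_{\ell-1}$, is unmarked, and is not served. Call this an *accident*.

The first part gives the main term of (4). Define $\operatorname{err}(\cdot,c)$ as the density of the second part after the remaining blank steps. It lies in $[0,1]$, and its mean is the probability of an accident for $c$.

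**Step 3: counting accidents.** Define the mutual informations
$$I_\ell=I(P_\ell;s_\ell),\qquad a_\ell=I(P_{\ell-1};y\mid z).$$
Then $I_{\ell-1}=I(P_{\ell-1};z)+a_\ell$. Given $(P_{\ell-1},z)$, the density of $x$ is at most 2, as it is for a blank step. Hence $I(P_{\ell-1};x\mid z)\le1$. Also $H(P_\ell\mid P_{\ell-1})\le1$. It follows that
$$I_\ell\le I(P_{\ell-1};z)+2=I_{\ell-1}-a_\ell+2.$$
Since $R$ contains at most $L$ of the $LM$ cells,
$$\sum_\ell a_\ell\le H(R)+2L\le L\log(eM)+2L.$$

The digit $y$ is uniform given $z$, so $a_\ell$ is the expectation of $\log\nu(y)$ under the actual distribution. The negative values contribute at least $-1$ to this expectation, because $u\log u\ge-1$ for $u\ge0$. Therefore
$$\Pr[\nu(y)>\Lambda]\le8(a_\ell+1)/r.$$

Every accident involves a cell counted by $\operatorname{col}(R)$, or the event $\nu(y)>\Lambda$, or the event in (6). Summing over the layers gives (5). ∎

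## 6. Proof of Theorem 1

### Parameters

Put $\rho=2^{-20}$. Apply Lemma 5 with $\varepsilon=\rho/4$ to a formula of size $n$, and take $\delta$ from Lemma 6. Let $C$ be a power of two that is sufficiently large in terms of $|\Sigma|$ and $\delta$. We assume $n$ is large.

Let $J$ be the least integer such that
$$K:=2^{12J}\ge\log n\,(\log\log n)^2.$$
For $0\le j\le J$, set
$$G_j=\mathbb F_2^{12J+6j},\qquad M_j=\max(1,\,2^{17j}/C^3),\qquad L_j=|G_j|/M_j,\qquad r_j=C^52^{5j}.$$
Use questions with $G=G_J$ and $t=CJ$. We project from larger to smaller $G_j$ by dropping coordinates. In this way functions on $G_j$ are also functions on $G$, with the same norms.

### The instance

Block $j$ is the block of Section 5 with parameters $L_j,M_j,r_j$. Its key is a question together with a *seed* of $b_j$ bits, where
$$2^{b_j}L_j4^{r_j}=2^{\sqrt K}r_j.$$
Since $r_j=O(K^{5/12})$, we have $b_j=(1+o(1))\sqrt K$. With this choice, block $j$ has exactly $Wr_j$ real arcs, where
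$$W=|\mathcal Q||\Omega|\,2^{\sqrt K-1}.$$

The seed identifies $G_j$ with the cells of the block, as follows. Its first $O(J^2)$ bits specify a binary $(\log L_j)\times(\log M_j)$ matrix $A$. The element $(c',c'')\in G_j$ is identified with the cell $(c'+Ac'',c'')$. For a uniform seed, two distinct elements share a layer with probability at most $1/L_j$. If $M_j=1$, they never do.

Consider a path whose keys contain the questions $q_0,\dots,q_J$. These questions mention $O(J^2)$ vertices. Call a labeling of those vertices *locally valid* if it satisfies all relations among them. The path is a **target** if, for every locally valid $\sigma$, there is a block $j$ in which the path serves the hash of $\sigma$ at $q_j$, projected to $G_j$.

We have $L_jr_j\le C^8K2^{-6j}$ and $\log|\mathcal Q|=O(J\log n)$. Hence
$$\log|\Omega|=\sum_j(2L_jr_j+b_j+\log|\mathcal Q|)=O(K+J\sqrt K+J^2\log n)=O(K).$$
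The whole instance can be built by enumeration in time $2^{O(K)}$.

### Completeness

Suppose $\sigma$ satisfies every relation. For each block and key, take all arcs serving the hash of $\sigma$ at that key's question. These arcs meet every target, so
$$\tau\le\sum_j\frac{Wr_j}{|G_j|}\le\frac{2C^5W}K. \tag{7}$$

### Soundness

Suppose the formula is unsatisfiable, and let $D$ be any set of at most $\delta W/8$ real arcs. We construct a target avoiding $D$.

Run the blank walk through block $j$ with a uniform key and a uniform entry state. For $c\in G_j$, define
$$\alpha_j(q,\omega,c)=\mathbb E^0[m_c\mid\text{question }q,\text{ entry state }\omega],$$
$$\beta_j(q,\omega,c)=\mathbb E^0[m_c\mid\text{question }q,\text{ exit state }\omega].$$
Let $D_j$ be the part of $D$ in block $j$. It contains a $|D_j|/(Wr_j)$ fraction of the block's real arcs. By Markov's inequality and the definition of marking,
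$$\mathbb E\alpha_j=\mathbb E\beta_j\le|D_j|/W. \tag{8}$$

**A random path.** Choose a question $q_0$ and a starting state $\omega_0$ uniformly and independently. Put $R_0=G_0$. For $j=0,\dots,J$, do the following.

1. If $j\ge1$, obtain $q_j$ from $q_{j-1}$ by a fresh random move. Let $R_j$ consist of all $c\in G_j$ such that $c+h_i(a)+h_i'(a')$ projects into $P_{j-1}$ for some $(a,a')\in\Phi_e$.
2. If $q_j$ is atypical, or $\mathbb E_c\,\alpha_j(q_j,\omega_j,c)>\delta$, or $|R_j|>C2^{-19j}|G_j|$, declare a *failure* and replace $R_j$ by $\emptyset$.
3. Choose a fresh uniform seed. Route through block $j$ by Lemma 7, applied to the conditional law of $(R_j,\omega_j)$ given the key. Let $\omega_{j+1}$ be the exit state and $P_j$ the set of unserved cells.
4. If $\mathbb E_c\,\beta_j(q_j,\omega_{j+1},c)>\delta$, declare a failure and replace $P_j$ by $\emptyset$.

The hypotheses of Lemma 7 hold. Step 2 ensures $|R_j|\le L_j$. By induction, $\omega_j$ is uniform and independent of $q_{j-1}$, the next move and the next seed taken together. So it is uniform given the key of block $j$, and the lemma makes $\omega_{j+1}$ uniform given that key as well. The resulting path always avoids $D$.

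Suppose there is no failure and $P_J=\emptyset$. Then the path is a target. Indeed, the hash of any locally valid $\sigma$ lies in $R_0$. If its hash at $q_j$ lies in $R_j$ and is not served, then it lies in $P_j$, and step 1 puts its hash at $q_{j+1}$ in $R_{j+1}$. Since $P_J$ is empty, the hash is served in some block.

It remains to show that this event has positive probability.

**Decay of the unserved cells.** Using the sets after any replacements, define
$$g_j(q,\omega,c)=\Pr[c\in R_j\mid q_j=q,\ \omega_j=\omega],$$
$$f_j(q,\omega,c)=\Pr[c\in P_j\mid q_j=q,\ \omega_{j+1}=\omega].$$
Given $q_{j-1}$, the move is independent of $(P_{j-1},\omega_j)$. Together with the independence noted above, a union bound gives
$$g_j\le Tf_{j-1}, \tag{9}$$
where $T$ acts separately for each $\omega$.

Obtain $\tilde\alpha_j$ from $\alpha_j$ by setting it to zero at every $(q,\omega)$ for which $q$ is atypical or the mean over $c$ exceeds $\delta$. Define $\tilde\beta_j$ in the same way. Both are sparse for each fixed $\omega$. The failure rules ensure that $g_j$ vanishes wherever $\tilde\alpha_j\ne\alpha_j$, and that $f_j$ vanishes wherever $\tilde\beta_j\ne\beta_j$.

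Writing $\omega$ and $\omega'$ for the entry and exit states of the blank walk, put
$$\varphi_j(q,\omega',c)=\big(\mathbb E^0[g_j(q,\omega,c)^p\,m_c\mid q,\omega']\big)^{1/p}.$$
Average (4) over the seed, which is independent of $(q_j,\omega_j,R_j)$, and apply Hölder's inequality. This gives
$$f_j\le\tilde\beta_j^{1/p'}\varphi_j+\operatorname{err}_j,\qquad \|\varphi_j\|_p=\|\tilde\alpha_j^{1/p}g_j\|_p, \tag{10}$$
where $\operatorname{err}_j\in[0,1]$ is the averaged error term.

To bound $\|\operatorname{err}_j\|_1$, divide (5) by $|G_j|$. The collision term is zero if $M_j=1$. Otherwise it is at most
$$(C2^{-19j})^2M_j=2^{-21j}/C.$$
The other term is
$$\frac{8\log M_j+40}{M_jr_j}\le\frac{(136j+40)\,2^{-22j}}{C^2}\le\frac{2^{-21j}}C.$$
Since $p=21/20$ and $C$ is large,
$$\|\operatorname{err}_j\|_p\le\|\operatorname{err}_j\|_1^{1/p}\le(2/C)^{1/p}\rho^j\le\frac{\rho^{j+1}}{2|\Sigma|^2}.$$

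Combine (9) and (10), and apply Lemma 6 for each $\omega$. We get
$$\|\varphi_j\|_p\le\frac\rho2\|\varphi_{j-1}\|_p+|\Sigma|^2\|\operatorname{err}_{j-1}\|_p.$$
As $\|\varphi_0\|_p\le1$, induction gives $\|\varphi_j\|_p\le\rho^j$. By (10),
$$\mathbb E|P_j|\le2\rho^j|G_j|. \tag{11}$$
In particular, $\Pr[P_J\ne\emptyset]\le2\cdot2^{-20J}\cdot2^{18J}=o(1)$.

**Probability of failure.** There are three sources.

- By (3) and $t=CJ$, an atypical question occurs with probability $o(1)$.
- By (8), the tests on $\alpha_j$ and $\beta_j$ fail with total probability at most $2|D|/(\delta W)\le1/4$.
- By (11), the set $R_j$ built in step 1 has expected density at most $2|\Sigma|^2\rho^{j-1}$. So the size tests fail with total probability at most $\sum_{j\ge1}2^{21-j}|\Sigma|^2/C\le1/4$.

Thus a target avoiding $D$ exists, and
$$\tau>\delta W/8. \tag{12}$$

### Conclusion

Equations (7) and (12) give a gap of $\Omega(K)$. Since $|\Omega|\le W/K$, Lemma 4 transfers this gap to both Cover and Domination. The instances have $\log N=O(K)$. For a small enough constant $c$, a $(c\log N)$-approximation therefore decides 3SAT in time
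$$2^{O(K)}=n^{O((\log\log n)^2)}. \qquad ∎$$

## 7. Proof of Theorem 3

We show that planar Hitting simulates every hypergraph of small degree and small edge size. The random construction and the union bound over all subsets are in the spirit of [CPST, PT].

**Lemma 8.** Let $H=(V,E)$ be a hypergraph whose degrees and edge sizes lie between 1 and $\Delta$, where $\Delta,|V|\ge2$. Let $\tau_H$ be the minimum size of a hitting set. In randomized time $|V|^{\Delta^{O(1)}}$, one can construct an integer $W$ and a Hitting instance such that $\mathrm{OPT}\le W\tau_H$ always, and $\mathrm{OPT}\ge W\tau_H/2$ with probability at least $2/3$.

*Proof.* **Construction.** Greedily partition $E$ into $d=\Delta^2$ matchings. Note that $|V|\le\Delta|E|\le d\tau_H$. Put $\varepsilon=(24d^3)^{-2}$ and $m=32/\varepsilon^2$. Let $\mathbb F$ be the smallest field of characteristic two whose size $k$ exceeds both $m$ and $|E|$. Identify the hyperedges with distinct nonzero elements of $\mathbb F$.

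Use one block with a single key, $m$ layers and alphabet $\mathbb F^2$. The *value* of an arc changing $y$ to $x$ is $[x,y]$. Assign the matchings to the layers cyclically, and let $E_\ell$ be the matching of layer $\ell$. Let $e_\ell(v)$ be the edge of $E_\ell$ containing $v$, or $0$ if there is none.

Start with $k$ tokens of each type $v\in V$ at every state. In layer $\ell$, send the $v$-tokens at each state along the $k$ outgoing arcs of value $e_\ell(v)$ by a uniform random bijection. All these bijections are independent. Each state then again holds $k$ tokens of each type. There are $W=k|\Omega|$ tokens of each type, and $P=W|V|$ in total.

The points are the paths of the tokens; coincident points do not affect the optimum. The rectangles are the arcs of each layer $\ell$ whose value is some $e\in E_\ell$. Such a rectangle contains exactly one token of each type $v\in e$, and no others. Taking all tokens whose types lie in an optimal hitting set gives $\mathrm{OPT}\le W\tau_H$.

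**Concentration.** Fix a set $S$ of tokens before the random choices. Let $\phi_\ell(v,s)$ be the fraction of the $v$-tokens at state $s$ after layer $\ell$ that lie in $S$. Given the earlier layers:

- The expectation of $\phi_\ell$ is $T_\ell\phi_{\ell-1}$, where $T_\ell$ averages over the incoming arcs of value $e_\ell(v)$.
- The expected number of rectangles of layer $\ell$ missed by $S$ is $Wu_\ell(\phi_{\ell-1})$, where
$$u_\ell(\phi)=\mathbb E_s\sum_{e\in E_\ell}\prod_{v\in e}(1-\phi(v,s)).$$

Consider a sequence $X_1,\dots,X_m$ of one of two kinds. Either $X_\ell$ is the number of missed rectangles in layer $\ell$, or $X_\ell=k\sum_{v,s}\chi_\ell(v,s)\phi_\ell(v,s)$ for fixed signs $\chi_\ell(v,s)\in\{\pm1\}$. A transposition in one bijection of layer $\ell$ changes $X_\ell$ by at most 2. Revealing the token moves one at a time therefore writes
$$\sum_\ell\big(X_\ell-\mathbb E[X_\ell\mid\text{earlier layers}]\big)$$
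as a sum of $mP$ martingale differences bounded by 2. By Azuma's inequality, each tail beyond $\varepsilon mP$ has probability at most $e^{-\varepsilon^2mP/8}=e^{-4P}$.

There are $2^P$ sets $S$ and $2^{mP/k}\le2^P$ sign patterns. So with probability at least $2/3$, every set $S$ that hits all rectangles satisfies
$$\mathbb E_\ell\|\phi_\ell-T_\ell\phi_{\ell-1}\|_1\le\varepsilon,\qquad \mathbb E_\ell\,u_\ell(\phi_{\ell-1})\le\varepsilon|V|. \tag{13}$$

**Decoding.** Let $S$ satisfy (13), and let $A_\ell$ average over digit $\ell$. By (1) and (13),
$$\mathbb E_\ell\|\phi_\ell-A_\ell\phi_{\ell-1}\|_1\le2\varepsilon.$$
All these functions take values in $[0,1]$, and $A_\ell$ is an orthogonal projection. Hence
$$\|\phi_\ell\|_2^2\le\|\phi_{\ell-1}\|_2^2-\|\phi_{\ell-1}-A_\ell\phi_{\ell-1}\|_2^2+2\|\phi_\ell-A_\ell\phi_{\ell-1}\|_1.$$
Telescoping gives $\mathbb E_\ell\|\phi_{\ell-1}-A_\ell\phi_{\ell-1}\|_2^2\le1/m+4\varepsilon\le5\varepsilon$. Consequently,
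$$\mathbb E_\ell\|\phi_\ell-\phi_{\ell-1}\|_1\le5\sqrt\varepsilon.$$

Split the layers into $m/d$ rounds of $d$ consecutive layers. Some round $I$ satisfies
$$\sum_{\ell\in I}\Big(\|\phi_\ell-\phi_{\ell-1}\|_1+\frac{u_\ell(\phi_{\ell-1})}{|V|}\Big)\le6d\sqrt\varepsilon.$$
Let $\phi$ be the function at the start of this round. Since $E_\ell$ is a matching, $|u_\ell(\phi)-u_\ell(\phi')|\le|V|\,\|\phi-\phi'\|_1$ for all $[0,1]$-valued $\phi'$. Therefore
$$\sum_{\ell\in I}u_\ell(\phi)\le12d^2\sqrt\varepsilon\,|V|\le\tau_H/2.$$

Choose a uniform state $s$, and select each $v$ independently with probability $\phi(v,s)$. In expectation, this selects $|S|/W$ vertices and misses at most $\tau_H/2$ hyperedges. Adding one vertex for each missed hyperedge shows that $\tau_H\le|S|/W+\tau_H/2$. ∎

*Proof of Theorem 3.* We apply Lemma 8 to the Lund–Yannakakis construction [LY]. Given $g\ge2$, take (LC1) with $\ell=O(\log g)$ and soundness below $1/(2g^2)$. Let $n_0$ be the size of each side.

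Take a family $\mathcal Z$ of maps $\Sigma\to\{0,1\}$ such that, for any two disjoint sets of size at most $g$, some map is 1 on the first and 0 on the second. A random map does this for a given pair with probability at least $4^{-g}$. So greedy selection finds such a family of size $2^{O(g)}$ in time $2^{g^{O(1)}}$.

The vertices of $H$ are the pairs (vertex, label). For every edge $e=(u,v)$ and every $z\in\mathcal Z$, include the hyperedge
$$\{(u,a):z(\pi_e(a))=0\}\cup\{(v,b):z(b)=1\}.$$
Delete isolated vertices. All degrees and edge sizes are $2^{O(g)}$.

A satisfying labeling gives $\tau_H\le2n_0$. Conversely, suppose a hitting set has size at most $gn_0/2$, and let $S_v$ be its set of labels at $v$. At least half the edges have $|S_u|,|S_v|\le g$. For these edges, the property of $\mathcal Z$ forces $\pi_e(S_u)\cap S_v\ne\emptyset$. Random labels from the lists then give value at least $1/(2g^2)$. So unsatisfiable formulas give $\tau_H>gn_0/2$.

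Lemma 8 now gives a gap of $g/8$ for Hitting. For $g=\lceil\log\log n\rceil$, the reduction takes time $2^{\operatorname{polylog}n}$, so $\log\log N=O(g)$. For constant $g$, it takes polynomial time. ∎

## 8. Other geometric objects

**Corollary 9.** Theorems 1 and 2 also hold for:

- covering points by axis-parallel cubes in $\mathbb R^3$;
- covering points by halfspaces in $\mathbb R^4$;
- hitting halfspaces, or axis-parallel boxes, in $\mathbb R^4$ by given points.

*Proof.* Replace the coordinates of a Cover instance by their ranks, which are integers in $[1,B]$ with $B=2N$. Consider a point $(x,y)$ and a rectangle $[a,b]\times[c,d]$. Each map below preserves incidence.

*Cubes.* Map the point to $(Bx,y,-y)$. Map the rectangle to the cube whose first projection is $[B(a-\frac12),B(b+\frac12)]$ and whose other two projections have upper ends $d$ and $-c$.

*Halfspaces.* The point lies in the rectangle exactly when
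$$5^{x-b}+5^{a-x}+5^{y-d}+5^{c-y}\le4.$$
The left side is the inner product of two vectors in $\mathbb R^4$, one determined by the point and one by the rectangle. Either vector can serve as the normal of a halfspace.

*Boxes.* Incidence means $(a,-b,c,-d)\le(x,-x,y,-y)$ coordinatewise. ∎

Dimension four is the threshold for halfspaces, since dimension three admits a PTAS [MuR].

The algorithm of [AES] also applies to boxes in $\mathbb R^3$. So, unless NP has randomized quasi-polynomial-time algorithms, the best ratio for hitting boxes by given points is $\Theta(\log\log N)$ in dimensions two and three, and $\Theta(\log N)$ in every higher fixed dimension.

Two questions remain. We do not know whether the tight bounds follow from $\mathrm P\ne\mathrm{NP}$ alone. Our proofs also do not apply to piercing rectangles by arbitrary points of the plane.

## References

- [AES] B. Aronov, E. Ezra, M. Sharir. Small-size ε-nets for axis-parallel rectangles and boxes. *SIAM J. Comput.*, 2010.
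- [BCM] S. Bhore, T. M. Chan, P. Manurangsi. Approximation algorithms for geometric maximum coverage. arXiv:2607.29160.
- [BG] H. Brönnimann, M. T. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete Comput. Geom.*, 1995.
- [BMMS] S. Bandyapadhyay, A. Maheshwari, S. Mehrabi, S. Suri. Approximating dominating set on intersection graphs of rectangles and L-frames. MFCS 2018; arXiv:1803.06216.
- [CG] T. M. Chan, E. Grant. Exact algorithms and APX-hardness results for geometric packing and covering problems. *Comput. Geom.*, 2014.
- [CPST] X. Chen, J. Pach, M. Szegedy, G. Tardos. Delaunay graphs of point sets in the plane with respect to axis-parallel rectangles. *Random Structures Algorithms*, 2009.
- [DS] I. Dinur, D. Steurer. Analytical approach to parallel repetition. STOC 2014.
- [EGR] K. Elbassioni, R. Gajjala, S. Ray. Tight approximation thresholds for geometric stabbing. arXiv:2607.28062.
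- [EL] T. Erlebach, E. J. van Leeuwen. Domination in geometric intersection graphs. LATIN 2008.
- [F] U. Feige. A threshold of ln n for approximating set cover. *J. ACM*, 1998.
- [KAR] V. S. Anil Kumar, S. Arya, H. Ramesh. Hardness of set cover with intersection 1. ICALP 2000.
- [LY] C. Lund, M. Yannakakis. On the hardness of approximating minimization problems. *J. ACM*, 1994.
- [M] D. Moshkovitz. Parallel repetition from fortification. FOCS 2014.
- [MR] D. Moshkovitz, R. Raz. Two-query PCP with subconstant error. *J. ACM*, 2010.
- [MuR] N. H. Mustafa, S. Ray. Improved results on geometric hitting set problems. *Discrete Comput. Geom.*, 2010.
- [NW] N. Nisan, A. Wigderson. Hardness vs randomness. *J. Comput. System Sci.*, 1994.
- [P] M. Pătraşcu. Unifying the landscape of cell-probe lower bounds. *SIAM J. Comput.*, 2011.
- [PT] J. Pach, G. Tardos. Tight lower bounds for the size of epsilon-nets. *J. Amer. Math. Soc.*, 2013.
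- [R] R. Raz. A parallel repetition theorem. *SIAM J. Comput.*, 1998.
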